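\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newenvironment{remark}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}
\newtheorem{theo}{{\sc \bf Theorem}}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Non-intersecting random walks with general steps]
{Large $n$ limit of non-intersecting random walks with general steps:
sine and Airy universality without determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $n$ random walks on $\Z$ that are in equilibrium in a slowly
varying potential and are conditioned to keep their order. The steps have
an arbitrary symmetric aperiodic distribution with five moments, and the
paths may also repel each other at short range. In general no
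determinantal formula is available for such an ensemble. We prove that the
top paths converge to the Airy line ensemble, so that the top particle has
Tracy--Widom fluctuations. The paths are allowed to have positive density,
in which case the fluctuations have size $n^{1/3}$ on the time scale
$n^{2/3}$. In the bulk we obtain the sine kernel wherever the spacing of
the paths is large. The results hold for the number of paths selected by
any positive chemical potential, and for a prescribed number of paths if
the steps are log-concave and there is no additional repulsion. The main
point of the proof is that, in regions of low density, the transfer
operator satisfies the commutation relations of free fermions up to an
error that is small in operator norm.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the work of Aptekarev, Bleher and Kuijlaars
\cite{ABK}, \cite{BK} on $n$ non-intersecting Brownian bridges with one
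starting point and two end points. At a fixed time these paths are
distributed as the eigenvalues of a Gaussian matrix with external source.
It was shown there that the local correlations are given by the sine kernel
in the bulk and by the Airy kernel at the edge, where the density vanishes
like a square root.

These limits are of interest because they should not depend on the Gaussian
nature of the model. If one reads the model as a matrix ensemble, one tests
this by changing the potential, and the determinantal structure survives.
If one reads it as an ensemble of paths, one changes the law of the steps.
Then the walks can jump over each other and the formula of Karlin and
McGregor \cite{KMG} fails, so that there is no correlation kernel and no
Riemann-Hilbert problem. This paper treats the second problem, for paths
that are in equilibrium in a confining potential.

In the physics literature, ordered paths describe the ledges of a crystal
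surface. The square root law for their density is due to Gruber and Mullins
\cite{GM} and Pokrovsky and Talapov \cite{PT}. Ferrari, Pr\"ahofer and
Spohn \cite{FPS} predicted that the last ledge follows the Airy process for
general short range interactions. St\'ephan \cite{Ste} made the
corresponding prediction for interacting quantum particles in a trap.

Proofs are known for solvable models, see e.g.\ \cite{Joh}, \cite{PS}, and
for free fermions in a general potential \cite{DL}. For general steps, the
results that we know of require the number of paths to be so small that the
whole ensemble is close to a Brownian one. Baik and Suidan \cite{BS}
obtained the sine and Airy limits for bridges whose number of steps is
extremely large compared with $n$. Denisov, FitzGerald and Wachtel
\cite{DFW} obtained the Airy line ensemble when $n$ grows more slowly than
the power $3/50$ of the number of steps. For paths in a potential, Ioffe,
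Velenik and Wachtel \cite{IVW} found the diffusive limit with $n$ fixed,
and Ferrari and Shlosman \cite{FS} and Dimitrov and Serio \cite{DS} then
let $n\to\infty$ in the limiting diffusion. There are also
characterizations of the Airy limit by a Gibbs property \cite{AH} and by
loop equations \cite{BH}. Their hypotheses include control of the edge on
the scale of its fluctuations, and we do not use them.

The predictions of \cite{FPS} concern paths of positive density. Then the
spacing in the bulk is comparable to the size of a step, and the bulk is
not close to a Brownian ensemble. Our aim is to cover this case, together
with all lower densities.
\medskip

We now describe the model. A pair $e=(x,y)\in\Z^2$ is called a step. We fix
$r_0\ge 0$. Two steps $e=(x,y)$ and $e'=(x',y')$ are {\em ordered} if
$(x-x')(y-y')>0$. They are {\em close} if the interval with end points
$x,y$ is at distance at most $r_0$ from the interval with end points
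$x',y'$. The data are the following.
\begin{itemize}
\item A symmetric probability distribution $p$ on $\Z$ with variance
$\sigma^2$ and $\sum_k|k|^5p(k)<\infty$. It is aperiodic, that is, the
differences of points in its support generate $\Z$.
\item An interaction $\zeta(e,e')=\zeta(e',e)\in[0,1]$, which is unchanged
when both steps are reversed. It is $0$ if the steps are not ordered, and
$1$ if they are not close. The basic example is {\em plain ordering}, where
$\zeta=1$ for all ordered pairs.
\item A potential $U:\Z\to(-\infty,+\infty]$ with $\sum_xe^{-U(x)}<\infty$.
\end{itemize}
For $X=\{x_1>\dots>x_n\}$ and $Y=\{y_1>\dots>y_n\}$ put $e_i=(x_i,y_i)$ and
\begin{equation}\label{defT}
\begin{aligned}
T_n(X,Y)&=\prod_iK(e_i)\prod_{i<j}\zeta(e_i,e_j),\\
K(x,y)&=e^{-U(x)/2}\,p(x-y)\,e^{-U(y)/2}.
\end{aligned}
\end{equation}
The matrix $T_n$ is symmetric and has non-negative entries. Its norm
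$\Lambda_n(U)$ satisfies
\begin{equation}\label{HS}
\Lambda_n(U)\le\|T_n\|_{HS}\le\|K\|_{HS}^n/\sqrt{n!}<\infty,
\qquad\Lambda_0(U)=1.
\end{equation}
So $\Lambda_n(U)$ is an eigenvalue with a unit eigenvector $\Psi\ge0$. The
{\em ensemble of $n$ paths} is the stationary reversible Markov chain
$X(t)=\{x_1(t)>\dots>x_n(t)\}$, $t\in\Z$, in which the sequence
$X_0,\dots,X_t$ has probability
\begin{equation}\label{chain}
\Lambda_n(U)^{-t}\,\Psi(X_0)\,T_n(X_0,X_1)\cdots T_n(X_{t-1},X_t)\,\Psi(X_t).
\end{equation}
If $T_n$ is irreducible and aperiodic, this is the limit of long ordered
bridges with arbitrary fixed end points, weighted by the interaction and by
$\exp(-\sum_{i,t}U(x_i(t)))$. Otherwise any choice of $\Psi$ is allowed.

Adding a constant to $U$ does not change (\ref{chain}). We say that $U$ is
{\em balanced} for $n$ if
\begin{equation}\label{balanced}
\Lambda_n(U)\ge\Lambda_m(U)\qquad\text{for all }m\ge0.
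\end{equation}

In the first two theorems $U(x)=V(x/N)-\mu$, where $N$ is large and $V$ is
fixed. We assume that $V$ is continuous on $[0,\infty)$ with $V(0)=0$ and
$\int_0^\infty e^{-V}<\infty$, that $V'$ is continuous and positive on
$(0,\infty)$, and that $V'(x)\sim cx^{\kappa-1}$ as $x\to0+$ for some
$c,\kappa>0$. For $x<0$ we take either $V(x)=V(-x)$, or $V(x)=+\infty$,
which is a wall. The case $V(x)=x$ with a wall is the area tilt of
\cite{IVW}, \cite{FS}. The case $V(x)=x^2$ is the random walk version of
the GUE, since non-intersecting Brownian bridges from $0$ to $0$ turn into
stationary paths in a quadratic potential after a change of space and time
variables.

We call $\mu$ a {\em chemical potential} for $n$ if $V(\cdot/N)-\mu$ is
balanced for $n$. Writing $\Lambda_m=\Lambda_m(V(\cdot/N))$, this means
that $m=n$ maximizes $e^{\mu m}\Lambda_m$. First we describe how $n$ and
$\mu$ are related.

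\begin{theo}\label{theo1}
\begin{enumerate}
\item[\rm (a)] Every $\mu$ is a chemical potential for some $n$. If $\mu>0$
is fixed and $N\to\infty$, then $n/N$ stays between two positive constants.
\item[\rm (b)] Assume plain ordering, and let $p$ be log-concave, that is,
its support is an interval and $p(k)^2\ge p(k-1)p(k+1)$. Then every $n\ge1$
has a chemical potential, namely $\mu=\log(\Lambda_{n-1}/\Lambda_n)$.
\item[\rm (c)] Let $n\to\infty$ with $n=O(N)$, and let $\mu$ be a chemical
potential for $n$. Then $\mu$ is positive and bounded, and $\mu\to0$ if and
only if $n/N\to0$. The number $b>0$ with $V(b)=\mu$ satisfies
$Nb\sqrt\mu\ge cn$ for some $c>0$.
\end{enumerate}
\end{theo}

The limit processes all have the same form. Let $W$ be continuous on $\R$
with $W(u)\ge-C(1+u^2)$. Then
\[ h=-\frac{d^2}{du^2}+W(u) \]
is essentially self-adjoint on $C_c^\infty(\R)$, see
\cite[Chapter X]{RS}. Let $P$ be its spectral projection for
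$(-\infty,0)$, and put
\begin{equation}\label{kernel}
\mathcal K(\tau,\tau')=\begin{cases}
e^{(\tau-\tau')h}P&\text{for }\tau\ge\tau',\\
-e^{(\tau-\tau')h}(1-P)&\text{for }\tau<\tau'.\end{cases}
\end{equation}
The {\em $W$-process} is the time dependent determinantal point process
whose correlation kernel is the integral kernel of (\ref{kernel}). For
$W=-\pi^2$ it is the extended sine process, and for $W(u)=u$ it is the
extended Airy process. In these two cases the kernel at a fixed time is
\[
\frac{\sin\pi(u-v)}{\pi(u-v)}\qquad\text{and}\qquad
\frac{\Ai(u)\Ai'(v)-\Ai'(u)\Ai(v)}{u-v}.
\]
The points of the extended Airy process form continuous curves
$\mathcal A_1>\mathcal A_2>\cdots$, the stationary Airy line ensemble
\cite{PS}, \cite{CH}. Convergence to a $W$-process will mean joint
convergence in distribution, in the vague topology, of the point
configurations at any finite set of times $\tau$.

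The following is the main result.

\begin{theo}\label{theo2}
Let $n\to\infty$ with $n=O(N)$, and let $\mu$ and $b$ be as in Theorem
{\rm\ref{theo1} (c)}. Put $\Sigma=[-b,b]$, or $\Sigma=[0,b]$ if there is a
wall.
\begin{enumerate}
\item[\rm (a)] Let $s\in\Sigma$, which may depend on $n$, and put
\begin{equation}\label{density}
\varrho=\frac{\sqrt{2(\mu-V(s))}}{\pi\sigma}.
\end{equation}
If $\varrho\to0$ and $\varrho N\dist(s,\partial\Sigma)\to\infty$, then the
points
\[ \varrho\,\bigl(x_i(\lfloor2\tau/(\sigma\varrho)^2\rfloor)-Ns\bigr),
\qquad i=1,\dots,n, \]
converge to the extended sine process.
\item[\rm (b)] Put $\ell=\bigl(\sigma^2N/(2V'(b))\bigr)^{1/3}$, and
interpolate the paths linearly. Then for every $k$,
\begin{equation}\label{airy}
\left(\frac{x_i(2\ell^2\tau/\sigma^2)-Nb}{\ell}\right)_{i\le k}
\longrightarrow\bigl(\mathcal A_i(\tau)\bigr)_{i\le k}
\end{equation}
in distribution, for uniform convergence on compact sets of $\tau$. In
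particular, $(x_1(0)-Nb)/\ell$ converges to the GUE Tracy--Widom
distribution.
\end{enumerate}
\end{theo}

\begin{remark}
If $n$ is of order $N$, then $\ell$ is of order $n^{1/3}$ and time is
scaled by $n^{2/3}$. Neither $p$ nor $\zeta$ has to be close to a solvable
case. The dense bulk enters (\ref{airy}) only through the number $\mu$, for
which we do not expect a closed formula. Part (a) then applies at distances
from the edge that are much larger than $n^{1/3}$ and much smaller than
$n$, and (\ref{density}) is the square root law of \cite{GM}, \cite{PT}. If
$n=o(N)$, part (a) applies throughout the bulk. The condition $\varrho\to0$
cannot be dropped, since the particles lie on a lattice.
\end{remark}

Both parts come from a single local statement.

\begin{theo}\label{theo3}
Consider a sequence of ensembles with fixed $p$ and $r_0$, in which $U$ is
balanced for $n$ and is uniformly bounded from below. Let $W$ be as above,
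and assume that $0$ is not an eigenvalue of $h$. Suppose that there are
centers $a\in\R$ and scales $\ell\to\infty$ such that for every $R$,
\begin{equation}\label{local}
\max_{|x-a|\le R\ell}\left|\frac{2\ell^2}{\sigma^2}U(x)
-W\Bigl(\frac{x-a}{\ell}\Bigr)\right|\to0.
\end{equation}
Then the points $(x_i(\lfloor2\ell^2\tau/\sigma^2\rfloor)-a)/\ell$ converge
to the $W$-process.
\end{theo}

\begin{remark}
Theorem \ref{theo3} also describes an equilibrium counterpart of the
transition from two intervals to one in \cite{ABK}. Let $V$ be a smooth
double well with a non-degenerate local maximum at $s_0$. For fixed $\mu$,
each edge where $V=\mu$ and $V'\ne0$ gives $W(u)=\pm u$. The two groups of
paths merge when $\mu$ passes $V(s_0)$. With
$\ell=(\sigma^2N^2/|V''(s_0)|)^{1/4}$ and
$\mu=V(s_0)+\lambda\sigma^2/(2\ell^2)$ we get $W(u)=-u^2-\lambda$. So the
inverted parabola kernel, found in \cite{SDLMS} for free fermions, is
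universal as well.
\end{remark}

\begin{remark}
Equilibrium and the symmetry of $p$ are essential for our proof. We do not
treat bridges of finite length without a potential, which is the exact
geometry of \cite{ABK}, \cite{BS}, and we obtain no Pearcey limit. Outside
the case of Theorem \ref{theo1} (b) we do not claim that every $n$ has a
chemical potential.
\end{remark}

The physical explanation in \cite{FPS}, \cite{Ste} is that dilute particles
which cannot pass each other behave as free fermions. For the ground state
energy of a dilute gas this is a theorem, see \cite{ARS}. The total energy
does not resolve the edge, however, because it is dominated by the bulk.
The new ingredient here is the operator norm estimate (\ref{main}), which
expresses the free fermion behavior locally and needs no information on the
bulk. The fermionic description of the limit is that of \cite{PS}, and the
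way we identify the state is modeled on the uniqueness of the ground state
of a free Fermi gas, see \cite{BR}.
\medskip

In Section 2 we write the transfer operator $S$ in terms of fermion
operators. In Sections 3 and 4 we show that the powers of $S$ reduce the
local kinetic energy of every vector. Then we make three reductions.
Section 5 replaces $S$ by the one-particle kernel $K$, Section 6 replaces
$K$ by $h$, and Section 7 replaces the observables by ones that involve
finitely many modes, which proves Theorem \ref{theo3}. Theorems
\ref{theo1} and \ref{theo2} follow in Section 8.

\section{The transfer operator and the fermion operators}

In Sections 2 and 3 we only assume that $U$ is balanced for $n$.

Let $\mathcal F$ be the real Hilbert space with orthonormal basis
$|X\rangle$, where $X$ runs over all finite subsets of $\Z$. On
$\mathcal F$ we define $S=\Lambda_n(U)^{-1}\bigoplus_{m\ge0}T_m$. By
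(\ref{balanced}),
\begin{equation}\label{contraction}
S=S^*,\qquad\|S\|=1,\qquad S\Psi=\Psi.
\end{equation}
Put $c_x|X\rangle=(-1)^{\#\{x'\in X:\,x'>x\}}|X\setminus\{x\}\rangle$ if
$x\in X$, and $c_x|X\rangle=0$ otherwise. Then
\[ c_xc_y+c_yc_x=0,\qquad c_xc_y^*+c_y^*c_x=\delta_{xy}. \]
For $f\in l^2(\Z)$ the operator $c(f)=\sum_xf(x)c_x$ has norm $\|f\|$.

For a finite set $\omega$ of steps $e_i=(x_i,y_i)$, $i=1,\dots,m$, we write
\[
w(\omega)=\prod_iK(e_i)\prod_{i<j}\zeta(e_i,e_j),\qquad
[\omega]=c^*_{x_1}\cdots c^*_{x_m}|\emptyset\rangle
\langle\emptyset|c_{y_m}\cdots c_{y_1}.
\]
The operator $[\omega]$ does not depend on the numbering of the steps. If
$w(\omega)\ne0$, then the steps are pairwise ordered, and
$[\omega]=|X\rangle\langle Y|$ with $X=\{x_i\}$ and $Y=\{y_i\}$. For a
function $\theta$ from the set of steps to $[0,1]$, we define
\[
S[\theta]=\Lambda_n(U)^{-1}\sum_\omega w(\omega)
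\prod_{e\in\omega}\theta(e)\,[\omega].
\]
Then $S[1]=S$, and both $S[\theta]$ and $S-S[\theta]$ have non-negative
entries. Let $|\Phi|$ be the vector of absolute values of the coordinates
of $\Phi\in\mathcal F$. It follows that
\begin{equation}\label{positive}
\|S[\theta]\Phi\|^2+\|(S-S[\theta])\Phi\|^2\le\bigl\|S|\Phi|\bigr\|^2
\le\|\Phi\|^2.
\end{equation}
In particular every $S[\theta]$ is a contraction.

We need two identities. Write $\zeta_e=\zeta(e,\cdot)$. If $w(\omega)\ne0$
and $e=(x,y)\in\omega$, then $c_x[\omega]=[\omega\setminus\{e\}]c_y$, while
$c_x[\omega]=0$ if no step of $\omega$ starts at $x$. Hence
\begin{equation}\label{id1}
c_xS=\sum_yK(x,y)\,S[\zeta_{(x,y)}]\,c_y.
\end{equation}
Next, fix a total order on the steps. For $\eta$ with values in $[0,1]$,
let $\eta^{<e}$ be equal to $\eta$ on the steps that precede $e$, and to
$1$ on all other steps. We have
\[
1-\prod_{e\in\omega}\eta(e)=\sum_{e\in\omega}(1-\eta(e))
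\prod_{e'\in\omega\setminus\{e\}}\eta^{<e}(e')
\]
and $[\omega]=c_x^*[\omega\setminus\{e\}]c_y$. Therefore
\begin{equation}\label{id2}
S[\theta]-S[\theta\eta]=\sum_{e=(x,y)}K(e)\theta(e)(1-\eta(e))\,
c_x^*\,S[\theta\zeta_e\eta^{<e}]\,c_y.
\end{equation}
We use (\ref{id2}) only when $\eta=1$ except on steps that are close to a
given step. Then the series converges absolutely in norm.

Finally we record the exclusion principle. For a finite interval
$J\subset\Z$, define the particle number and the kinetic energy of $\Phi$
in $J$ by
\[
Q_J(\Phi)=\sum_{x\in J}\|c_x\Phi\|^2,\qquad
E_J(\Phi)=\sum_{x,\,x+1\in J}\|(c_{x+1}-c_x)\Phi\|^2.
\]
Let $g_0,\dots,g_{|J|-1}$ be the orthonormal eigenvectors of the discrete
Neumann Laplacian on $J$. The vector $g_0$ is constant, and the eigenvalues
are $\lambda_j=4\sin^2(\pi j/(2|J|))\ge4j^2/|J|^2$. We have
$Q_J=\sum_j\|c(g_j)\Phi\|^2$ and $E_J=\sum_j\lambda_j\|c(g_j)\Phi\|^2$, so
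that for $m\ge1$,
\begin{equation}\label{high}
\sum_{j\ge m}\|c(g_j)\Phi\|^2\le\frac{|J|^2}{4m^2}E_J(\Phi).
\end{equation}
If $\|\Phi\|\le1$, each of the first $m$ terms of $Q_J$ is at most $1$.
Optimizing over $m$ gives
\begin{equation}\label{pauli}
Q_J(\Phi)\le C+C\bigl(|J|^2E_J(\Phi)\bigr)^{1/3}.
\end{equation}

\section{A dissipation inequality}

Let $\Phi\in\mathcal F$ and put
\[
\rho(y)=\|c_y\Phi\|^2,\qquad u_y=e^{-U(y)/2}c_y\Phi,\qquad
v_x=\sum_yp(x-y)\,S[\zeta_{(x,y)}]\,u_y.
\]
By (\ref{id1}) we have $c_xS\Phi=e^{-U(x)/2}v_x$. Since $v_x$ is an
average,
\[
\sum_yp(x-y)\|S[\zeta_{(x,y)}]u_y-v_x\|^2
=\sum_yp(x-y)\|S[\zeta_{(x,y)}]u_y\|^2-\|v_x\|^2.
\]
We add $\sum_yp(x-y)\|(S-S[\zeta_{(x,y)}])u_y\|^2$ to both sides. The left
side is then at least $\frac12D(x)$, where
\[ D(x)=\sum_yp(x-y)\|Su_y-v_x\|^2. \]
On the right side we use (\ref{positive}). The result is
\begin{equation}\label{diss}
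\|v_x\|^2+\tfrac12D(x)\le\sum_yp(x-y)e^{-U(y)}\rho(y).
\end{equation}

The function $D$ controls the kinetic energy of $S\Phi$. Indeed, suppose
that $z-z'=k-k'$ with $k,k'$ in the support of $p$. Comparing both $v_z$
and $v_{z'}$ with $Su_{z-k}$, we find
\[ \|v_z-v_{z'}\|\le(D(z)/p(k))^{1/2}+(D(z')/p(k'))^{1/2}. \]
By aperiodicity, $1$ is a finite sum of such differences $k-k'$. So there
are $C$ and $r_1$, depending only on $p$, with
$\|v_{x+1}-v_x\|^2\le C\sum_{|z-x|\le r_1}D(z)$. If
$|U|\le\varepsilon\le3$ at $x$ and at $x+1$, we conclude that
\begin{equation}\label{grad}
\|(c_{x+1}-c_x)S\Phi\|^2\le C\sum_{|z-x|\le r_1}D(z)
+C\varepsilon^2\|c_xS\Phi\|^2.
\end{equation}

\section{Smoothing by the transfer operator}

In Sections 4--7 we are in the situation of Theorem \ref{theo3}. After a
translation we may assume $0\le a<1$. We take $\ell$ sufficiently large.
Constants may depend on the size $R$ of the window and on fixed test
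functions and rescaled times, but not on $\ell$, $n$, or the vectors
involved. We have $e^{-U}\le C$ everywhere, and $|U(x)|\le C\ell^{-2}$ for
$|x|\le R\ell$.

Write $Q_L$ and $E_L$ for $Q_J$ and $E_J$ with $J=[-L,L]\cap\Z$, and put
\[ \mathcal E_R(\Phi)=E_{R\ell}(\Phi)+\ell^{-2}Q_{R\ell}(\Phi). \]
In this section we prove that for all $\|\Phi\|\le1$ and all integers
$t\ge0$,
\begin{equation}\label{smooth}
\mathcal E_R(S^t\Phi)\le C\ell\,\bigl(1+\min(t,\ell^2)\bigr)^{-3/2}.
\end{equation}

Let $L\le(R+5)\ell$ and $4(r_1+1)\le r\le\ell$. Choose a smooth function
$0\le\chi\le1$ with $|\chi''|\le Cr^{-2}$, which is $1$ for
$|x|\le L+r/4$ and $0$ for $|x|\ge L+r/2$. Put
$Q_\chi(\Phi)=\sum_x\chi(x)\|c_x\Phi\|^2$. We multiply (\ref{diss}) by
$\chi(x)e^{-U(x)}$ and sum over $x$. This gives
\[
Q_\chi(S\Phi)+\tfrac14\sum_x\chi(x)D(x)
\le\sum_y\rho(y)\,e^{-U(y)}\,\bigl(p*(\chi e^{-U})\bigr)(y).
\]
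Since $p$ has mean zero, $|p*\chi-\chi|\le Cr^{-2}$. So for $|y|\le L+r$
the coefficient of $\rho(y)$ is at most $\chi(y)+Cr^{-2}$. For the other
$y$ we use $\rho\le1$. They contribute at most
$C\sum_{j\ge r/2}\sum_{|k|\ge j}p(k)\le Cr^{-4}$. Together with
(\ref{grad}), whose last term sums to $O(\ell^{-3})$, we get
\begin{equation}\label{cacc}
Q_\chi(S\Phi)+cE_L(S\Phi)\le Q_\chi(\Phi)+Cr^{-2}\bigl(1+Q_{L+r}(\Phi)\bigr).
\end{equation}
This is an energy inequality of the kind used in parabolic regularity
theory, and we iterate it in the usual way, with (\ref{pauli}) in the role
of the Sobolev inequality. Define
\[
Q(L,t)=1+\sup_{\|\Phi\|\le1}Q_L(S^t\Phi),\qquad
E(L,t)=\sup_{\|\Phi\|\le1}E_L(S^t\Phi).
\]
Both are non-increasing in $t$, because $S$ is a contraction.

Let $t_0\le t\le\ell^2$, where $t_0$ is a large constant, and take
$r=\sqrt t$ and $t'=\lfloor t/2\rfloor$. Adding (\ref{cacc}) for the
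vectors $S^{t-2}\Phi$ and $S^{t-1}\Phi$, we obtain
\[
cE_L(S^t\Phi)\le Q_\chi(S^{t-2}\Phi)-Q_\chi(S^t\Phi)+Ct^{-1}Q(L+r,t').
\]
The difference on the right is equal to
\[
\sum_x\chi(x)\langle c_xS^{t'}\Phi_+,c_xS^{t'}\Phi_-\rangle,\qquad
\Phi_\pm=S^{t-t'-2}(1\pm S^2)\Phi.
\]
By (\ref{contraction}) and the spectral theorem, $\|\Phi_+\|\le2$ and
$\|\Phi_-\|\le C/t$. So the Cauchy-Schwarz inequality gives
\begin{equation}\label{EQ}
E(L,t)\le Ct^{-1}Q(L+\sqrt t,t').
\end{equation}
We insert this in (\ref{pauli}) and use $t\le\ell^2$. For
$q(L,t)=\sqrt t\,Q(L,t)/\ell$ the result is
\[ q(L,t)\le C\,q(L+\sqrt t,t')^{1/3}. \]
Start from $L\le(R+1)\ell$ and repeat this until the time drops below
$t_0$. The radius grows by less than $4\ell$ in total. At the last stage
$q\le C$, since $Q_J\le|J|$. Hence $q(L,t)\le C$, that is,
$Q(L,t)\le C\ell t^{-1/2}$. By (\ref{EQ}) we then have
$E(R\ell,t)\le C\ell t^{-3/2}$.

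This proves (\ref{smooth}) for $t_0\le t\le\ell^2$. For $t<t_0$ it follows
from $\|c_x\|=1$, and for $t>\ell^2$ it follows by monotonicity.

\section{First reduction $S\mapsto K$}

For a determinantal transfer operator the difference
\[ \Delta(f)=c(f)S-Sc(Kf) \]
would be zero. We estimate it for functions $f$ on $\Z$ that are supported
in $|x|\le R\ell$ and satisfy
\begin{equation}\label{test}
|f(x)|\le C\ell^{-1/2},\qquad|f(x+1)-f(x)|\le C\ell^{-3/2}.
\end{equation}

We write $e=(x,y)$, $e'=(x',y')$, $e''=(x'',y'')$, and
\[ B(e,e')=K(e)K(e')(1-\zeta(e,e')). \]
By (\ref{id1}), and by (\ref{id2}) with $\theta=1$ and $\eta=\zeta_e$,
\begin{align*}
\Delta(f)&=-\sum_ef(x)K(e)\,(S-S[\zeta_e])\,c_y\\
&=-\sum_{e,e'}f(x)B(e,e')\,c_{x'}^*\,S[\zeta_{e'}\zeta_e^{<e'}]\,c_{y'}c_y.
\end{align*}
We apply (\ref{id2}) once more, now with $\theta=\zeta_{e'}\zeta_e^{<e'}$,
and with $\eta$ equal to $1$ on the steps that precede $e'$ and to
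$\zeta_e$ on the others. Then $\theta\eta=\zeta_e\zeta_{e'}$, which is
symmetric in $e$ and $e'$. In the term with $S[\zeta_e\zeta_{e'}]$ we
exchange $e$ and $e'$ and use $c_yc_{y'}=-c_{y'}c_y$. This exchange is what
remains of the cancellation in the Karlin-McGregor formula. We arrive at
\begin{equation}\label{Delta}
\begin{aligned}
\Delta(f)={}&-\frac12\sum_{e,e'}B(e,e')\,
\bigl(f(x)c_{x'}^*-f(x')c_x^*\bigr)\,S[\zeta_e\zeta_{e'}]\,c_{y'}c_y\\
&-\sum_{e,e',e''}f(x)B(e,e')K(e'')\,c_{x'}^*c_{x''}^*\,
S_{e,e',e''}\,c_{y''}c_{y'}c_y,
\end{aligned}
\end{equation}
with certain contractions $S_{e,e',e''}$. Only steps $e'$ and $e''$ that
are close to $e$ contribute.

In each term of (\ref{Delta}) there is a discrete derivative on both sides
of the contraction. To see this, fix the displacements $k,k',k''$ of the
steps and put $d=1+r_0+|k|+|k'|+|k''|$, where $k''$ is omitted in the first
sum. All end points lie within distance $d$ of $x$, so for given $x$ there
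are at most $(2d+1)^2$ terms. Let $\|\Phi\|,\|\Phi'\|\le1$ and put
\[ G_\Phi(x)=\sum_{|z-x|\le d}\|(c_{z+1}-c_z)\Phi\|. \]
Since $c_{y'}c_y=c_{y'}(c_y-c_{y'})$, we have
\[
\|c_{y''}c_{y'}c_y\Phi\|\le\|c_{y'}c_y\Phi\|\le G_\Phi(x),\qquad
\|c_{x''}c_{x'}\Phi'\|\le G_{\Phi'}(x),
\]
and by (\ref{test}),
\[
\|(f(x)c_{x'}-f(x')c_x)\Phi'\|\le C\ell^{-1/2}
\bigl(G_{\Phi'}(x)+d\ell^{-1}\|c_x\Phi'\|\bigr).
\]

If $d\le\ell$, then only $|x|\le(R+1)\ell$ contributes, and the sum of
$G_\Phi(x)^2$ over these $x$ is at most $(2d+1)^2\mathcal E_{R+3}(\Phi)$.
We also have $K(x,y)\le Cp(x-y)$. By the Cauchy-Schwarz inequality in $x$,
the contribution of $k,k',k''$ to $|\langle\Phi',\Delta(f)\Phi\rangle|$ is
at most
\[
Cp(k)p(k')p(k'')\,d^4\,\ell^{-1/2}\,
\mathcal E_{R+3}(\Phi')^{1/2}\,\mathcal E_{R+3}(\Phi)^{1/2}.
\]
If $d>\ell$, we bound all operators by their norms and use
$\sum_x|f(x)|\le C\ell^{1/2}$. The contribution is then at most
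$Cp(k)p(k')p(k'')d^2\ell^{1/2}$, and $d^2\le d^5\ell^{-3}$. In both bounds
the factor $p(k'')$ is absent for the first sum. As $p$ has five moments,
we obtain
\begin{equation}\label{onestep}
|\langle\Phi',\Delta(f)\Phi\rangle|\le C\ell^{-1/2}
\mathcal E_{R+3}(\Phi')^{1/2}\mathcal E_{R+3}(\Phi)^{1/2}+C\ell^{-5/2}.
\end{equation}

Now let $c\ell^2\le t\le C\ell^2$, and let $f_0,\dots,f_t$ be functions as
in (\ref{test}), with common constants. We have the telescoping sum
\[
c(f_0)S^t-S^tc(f_t)=\sum_{j=0}^{t-1}S^j
\bigl[\Delta(f_j)+Sc(Kf_j-f_{j+1})\bigr]S^{t-1-j}.
\]
By (\ref{onestep}), (\ref{smooth}) and $S=S^*$,
\[
\|S^j\Delta(f_j)S^{t-1-j}\|\le
C\ell^{1/2}(1+j)^{-3/4}(t-j)^{-3/4}+C\ell^{-5/2}.
\]
The sum of $(1+j)^{-3/4}(t-j)^{-3/4}$ over $j$ is
$O(t^{-1/2})=O(\ell^{-1})$. This gives our basic estimate
\begin{equation}\label{main}
\|c(f_0)S^t-S^tc(f_t)\|\le\sum_{j=0}^{t-1}\|Kf_j-f_{j+1}\|+C\ell^{-1/2}.
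\end{equation}

\section{Second reduction $K\mapsto h$}

Put $\delta=\sigma^2/(2\ell^2)$. We discretize real functions
$f\in L^2(\R)$ by
\[ (\iota f)(x)=\ell^{1/2}\int_{(x-a)/\ell}^{(x+1-a)/\ell}f(u)\,du. \]
Then $\|\iota f\|\le\|f\|$ and
$\langle\iota f,\iota g\rangle\to\langle f,g\rangle$. For $f\in L^2(\R)$ we
write $c(f)$ instead of $c(\iota f)$.

If $f\in C_c^\infty(\R)$, then $\iota f$ satisfies (\ref{test}), and
Taylor's formula gives $p*\iota f=\iota f+\delta\,\iota(f'')+O(\ell^{-3})$
in $l^2(\Z)$. By (\ref{local}) we have
$e^{-U(x)/2}=1-\frac\delta2W((x-a)/\ell)+o(\delta)$ on every window. At
distance more than $\ell$ from the support of $\iota f$, the function
$K\iota f$ has norm $O(\ell^{-5})$. Thus
\begin{equation}\label{taylor}
\|K\iota f-\iota f+\delta\,\iota(hf)\|=o(\delta).
\end{equation}
Let $F(r)$ be a polynomial in $r$ with coefficients in $C_c^\infty(\R)$,
and let $\delta t\to\tau>0$. We use (\ref{main}) with
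$f_j=\iota F(j\delta)$. By (\ref{taylor}),
\begin{equation}\label{path}
\limsup\|c(F(0))S^t-S^tc(F(\tau))\|\le\int_0^\tau\|F'(r)+hF(r)\|\,dr.
\end{equation}

Let $\mathcal D_+$ and $\mathcal D_-$ be the spaces of functions whose
spectral support for $h$ is a compact subset of $(0,\infty)$ and of
$(-\infty,0)$, respectively. Their sum is dense in $L^2(\R)$, because $0$
is not an eigenvalue. For $f\in\mathcal D_\pm$, the Taylor series of
$e^{-rh}f$ and its derivative converge in the graph norm of $h$, uniformly
for $r\in[0,\tau]$. We truncate the series and approximate its coefficients
in the graph norm by functions in $C_c^\infty(\R)$, which is possible by
essential self-adjointness. This gives polynomials $F$ for which
$F(0)-f$, $F(\tau)-e^{-\tau h}f$, and the integral in (\ref{path}) are
arbitrarily small. Hence for $f\in\mathcal D_\pm$ we have, in operator
norm,
\begin{equation}\label{free}
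\begin{aligned}
c(f)S^t&=S^tc(e^{-\tau h}f)+o(1),\\
c(f)^*S^t&=S^tc(e^{\tau h}f)^*+o(1).
\end{aligned}
\end{equation}
The second relation is the adjoint of the first one for the function
$e^{\tau h}f$.

We apply (\ref{free}) to $\Psi=S^t\Psi$. It follows that
$\limsup\|c(f)\Psi\|\le\|e^{-\tau h}f\|$ and
$\limsup\|c(f)^*\Psi\|\le\|e^{\tau h}f\|$ for every $\tau>0$. Letting
$\tau\to\infty$, we find
\begin{equation}\label{sea}
c(f)\Psi\to0\quad\text{for }f\in\mathcal D_+,\qquad
c(f)^*\Psi\to0\quad\text{for }f\in\mathcal D_-.
\end{equation}

The relations (\ref{free}) and (\ref{sea}) determine the limit of every
expression
\[ \langle\Psi,A_1S^{t_2-t_1}A_2\cdots S^{t_k-t_{k-1}}A_k\Psi\rangle, \]
where $\tau_1\le\dots\le\tau_k$, $t_i=\lfloor\tau_i/\delta\rfloor$, and
$A_i$ is $c(f_i)$ or $c(f_i)^*$ with $f_i\in L^2(\R)$. By linearity and
density we may assume $f_i\in\mathcal D_\pm$. If $A_1^*$ is one of the
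operators in (\ref{sea}), the limit is zero. Otherwise $A_1$ is such an
operator. Then we move it to the right with (\ref{free}) and the
anticommutation relations, until it reaches $\Psi$ and gives $o(1)$. By
induction on $k$, the limit is given by Wick's rule. For $i<j$ the only
non-zero contractions are
\begin{align*}
\langle f_i,e^{(\tau_j-\tau_i)h}Pf_j\rangle
&\qquad\text{if }A_i=c(f_i)^*,\ A_j=c(f_j),\\
\langle f_i,e^{-(\tau_j-\tau_i)h}(1-P)f_j\rangle
&\qquad\text{if }A_i=c(f_i),\ A_j=c(f_j)^*.
\end{align*}
In particular, let $\nu(f)=c(f)^*c(f)$, and suppose that functions $f_i$
which belong to the same time are orthogonal. Then
\begin{multline}\label{wick}
\langle\Psi,\nu(f_1)S^{t_2-t_1}\nu(f_2)\cdots
S^{t_k-t_{k-1}}\nu(f_k)\Psi\rangle\\
\longrightarrow
\det\bigl(\langle f_i,\mathcal K(\tau_i,\tau_j)f_j\rangle\bigr)_{i,j=1}^k.
\end{multline}

We also note that the operators (\ref{kernel}) have continuous kernels. For
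$\tau>0$ the operator $H=e^{-\tau h/2}(1-P)$ maps $L^2(\R)$ into the domain
of $h$, and so boundedly into $C^1[-R,R]$. Thus
$(Hf)(u)=\langle H_u,f\rangle$ with $H_u$ continuous in $u$, and $H^2$ has
the kernel $\langle H_u,H_v\rangle$. Next, let $f,g\in L^2(\R)$ be
probability densities on a subinterval of $[-R,R]$ of length $\eta$. By
(\ref{wick}) with $k=1$, and by (\ref{smooth}) for $\Psi=S^t\Psi$,
\[
\|P(f-g)\|^2=\lim\|c(f-g)\Psi\|^2
\le\limsup\,\ell\,(\eta\ell+2)\,\mathcal E_{R+1}(\Psi)\le C\eta.
\]
So $Pf$ tends to a vector $P_u$ when $f$ concentrates at $u$, and $P_u$ is
continuous in $u$. For $\tau\ge0$ the kernel of $e^{\tau h}P$ is
$\langle P_u,e^{\tau h}P_v\rangle$.

\section{Third reduction $M\mapsto M^{(m)}$ and proof of Theorem \ref{theo3}}

Fix $\tau_1<\dots<\tau_k$ and put $t_i=\lfloor\tau_i/\delta\rfloor$. Let
$R$ and $m_0$ be positive integers. Let $\varphi_1,\dots,\varphi_k\ge0$
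vanish outside $[-R,R)$ and be constant on the intervals
$[j/m_0,(j+1)/m_0)$. Let $M_i$ be the operator that multiplies $|X\rangle$
by $\exp(-\sum_{x\in X}\varphi_i((x-a)/\ell))$. By (\ref{chain}), the joint
Laplace functional of the rescaled configurations is
\begin{equation}\label{laplace}
\langle\Psi,M_1S^{t_2-t_1}M_2\cdots S^{t_k-t_{k-1}}M_k\Psi\rangle.
\end{equation}

Let $m$ be a multiple of $m_0$. Divide $[-R,R)$ into cells of length $1/m$,
let $J_j\subset\Z$ be the corresponding lattice intervals, and let
$\varphi_{ij}$ be the value of $\varphi_i$ on the $j$th cell. Let $\beta_j$
be the normalized indicator function of $J_j$, and put
$\nu_j=c(\beta_j)^*c(\beta_j)$. The $\nu_j$ are commuting projections, and
we define the contractions
\begin{equation}\label{Mm}
M_i^{(m)}=\exp\Bigl(-\sum_j\varphi_{ij}\nu_j\Bigr)
=\prod_j\bigl(1-(1-e^{-\varphi_{ij}})\nu_j\bigr).
\end{equation}

The number operator $\sum_{x\in J_j}c_x^*c_x$ is the sum of $\nu_j$ and of
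the projections $c(g)^*c(g)$, where $g$ runs over the non-constant Neumann
eigenvectors of $J_j$. All these projections commute, and $M_i=M_i^{(m)}$
on the subspace where those with non-constant $g$ vanish. Using
(\ref{high}) for the sum over all non-constant modes, we therefore have
\[
\|(M_i-M_i^{(m)})\Phi\|^2\le\sum_j\tfrac14|J_j|^2E_{J_j}(\Phi)
\le\frac{C\ell^2}{m^2}\,\mathcal E_{R+1}(\Phi)
\]
for $\ell\ge m$. By (\ref{smooth}) this gives
\[ \|(M_i-M_i^{(m)})S^t\|\le C/m\qquad\text{for }t\ge c\ell^2, \]
with $C$ independent of $m$. In (\ref{laplace}) every $M_i$ is followed by
such a power of $S$, since $\Psi=S^t\Psi$. So replacing all $M_i$ by
$M_i^{(m)}$ changes (\ref{laplace}) by $O(1/m)$.

For fixed $m$ we expand the products (\ref{Mm}) and apply (\ref{wick}).
This is allowed because $\beta_j$ differs by $o(1)$ in norm from the
discretization of the normalized indicator function of the $j$th cell. The
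limit is the Fredholm series
\begin{equation}\label{fredholm}
\det\bigl(1-(1-e^{-\varphi})\mathcal K\bigr)
_{L^2(\{\tau_1,\dots,\tau_k\}\times[-R,R))},
\end{equation}
except that the kernel is replaced by its averages over pairs of cells. As
$m\to\infty$ these averages converge uniformly to the continuous kernel,
and by Hadamard's inequality the Fredholm series converge as well. Hence
(\ref{laplace}) tends to (\ref{fredholm}).

By (\ref{smooth}) the expected number of particles in each window is
bounded. So the point processes are tight, and the convergence extends by
uniform approximation to continuous $\varphi_i\ge0$ with compact support.
Every limit point thus has the Laplace functional (\ref{fredholm}), which
is that of the $W$-process. Theorem \ref{theo3} is proved.

\section{Proof of Theorems \ref{theo1} and \ref{theo2}}

We begin with bounds for $\Lambda_m$. Since $V\ge0$ and $\zeta\le1$, we
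have $\Lambda_m\le1$. Let $\gamma_r$ be the norm of the matrix $p(x-y)$
restricted to an interval of $r$ sites, so that $\gamma_r\to1$ as
$r\to\infty$. Suppose that $m$ such intervals, at mutual distances larger
than $r_0$, fit in the set where $V(x/N)\le v$. Confining one path to each
interval, we get
\begin{equation}\label{strips}
\Lambda_m\ge(\gamma_re^{-v})^m.
\end{equation}

By (\ref{HS}) the sequence $e^{\mu m}\Lambda_m$ tends to zero, so it has a
maximizer $n$. For $U=V(\cdot/N)$ we have $\|K\|_{HS}^2\le CN$. Then
$e^{\mu n}\Lambda_n\ge1$ and (\ref{HS}) give $n\le CN$ when $\mu$ is
bounded. If moreover $\mu\ge\mu_0>0$, we take $v=\mu_0/3$,
$\gamma_r\ge e^{-\mu_0/3}$ and $m\ge cN$ in (\ref{strips}). This gives
$e^{\mu n}\ge e^{\mu m}\Lambda_m\ge e^{m\mu_0/3}$, so that $n\ge cN$. This
proves part (a) of Theorem \ref{theo1}.

For part (b) we use the four functions theorem \cite{AD}. It says that if
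non-negative functions on a finite distributive lattice satisfy
\begin{equation}\label{four}
F_1(z)F_2(z')\le F_3(z\vee z')F_4(z\wedge z'),
\end{equation}
then $\sum F_1\sum F_2\le\sum F_3\sum F_4$. We take arrays $z_i(t)$, with
$1\le i\le n+1$ and $t\in\Z/2L\Z$, whose entries lie in a finite interval
or are $\pm\infty$. Each $F_j$ is supported on arrays that are strictly
decreasing in $i$, and there it is the product of $K(z_i(t),z_i(t+1))$ over
the finite rows. For $F_1$ all rows are finite. For $F_2$ the first row is
identically $+\infty$ and the last row is identically $-\infty$. For $F_3$
only the first row is infinite, and for $F_4$ only the last. Maxima and
minima preserve the strict ordering, and log-concavity gives
\[ K(x,y)K(x',y')\le K(x\vee x',y\vee y')K(x\wedge x',y\wedge y'). \]
So (\ref{four}) holds. Letting the interval grow, we obtain
\[ \Tr T_{n+1}^{2L}\,\Tr T_{n-1}^{2L}\le(\Tr T_n^{2L})^2. \]
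As $L\to\infty$ this gives $\Lambda_{n+1}\Lambda_{n-1}\le\Lambda_n^2$. All
$\Lambda_m$ are positive by (\ref{strips}). Thus $\log\Lambda_m$ is concave
in $m$, and part (b) follows.

In part (c), comparison with $m=0$ gives $\mu\ge0$. Since $n=O(N)$, we have
$\Lambda_{2n}\ge e^{-Cn}$ by (\ref{strips}), and comparison with $m=2n$
gives $\mu\le C$. The proof of part (a) now shows that $n/N\to0$ implies
$\mu\to0$. It remains to prove that
\begin{equation}\label{count}
n\le C(1+Nb\sqrt\mu),
\end{equation}
since this implies all the other assertions. For $\mu>1$ it follows from
$n=O(N)$, so let $\mu\le1$.

We take $\Phi=\Psi$ in Section 3. Then $\rho$ is the mean density of
particles, $\rho=0$ where $U=\infty$, and $\|v_x\|^2=e^{U(x)}\rho(x)$
elsewhere. Summing (\ref{diss}) over $x$, we get
\[ \sum_{U(x)<\infty}2\sinh(U(x))\,\rho(x)+\tfrac12\sum_xD(x)\le0. \]
Because $U\ge-\mu$, it follows that
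\[ 2\sum_{0<U(x)<\infty}U(x)\rho(x)+\tfrac12\sum_xD(x)\le3\mu n. \]
So the interval $J=\{x:U(x)\le3\mu\}$ satisfies $Q_J(\Psi)\ge n/2$, and
$E_J(\Psi)\le C\mu n$ by (\ref{grad}). On bounded parts of $(0,\infty)$ we
have $V'(x)\asymp x^{\kappa-1}$ and $V(x)\asymp x^\kappa$, so that
$|J|\le C(1+Nb)$. Now (\ref{pauli}) gives
$n\le C+C((1+Nb)^2\mu n)^{1/3}$, and this implies (\ref{count}). The proof
of Theorem \ref{theo1} is complete.
\medskip

For Theorem \ref{theo2} we apply Theorem \ref{theo3}, noting that
$U\ge-\mu$ is uniformly bounded from below. In part (a) we take $a=Ns$ and
$\ell=1/\varrho$. Then $2\ell^2\sigma^{-2}(V(s)-\mu)=-\pi^2$. So
(\ref{local}) holds with $W=-\pi^2$, provided that
\[ V(s+\ell u/N)-V(s)=o(\mu-V(s)) \]
uniformly for bounded $u$. By assumption
$\ell/N=o(\dist(s,\partial\Sigma))$. If $|s|\ge b/2$, then
$\mu-V(s)\asymp b^{\kappa-1}(b-|s|)$, while the left side is
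$O(b^{\kappa-1}\ell/N)$. If $|s|<b/2$, then $\mu-V(s)\asymp b^\kappa$,
while the left side is $o(b^\kappa)$. This proves part (a).

In part (b) we take $a=Nb$. Since $V'(b)\asymp\mu/b$, Theorem
\ref{theo1} (c) gives
\[
\ell^3\asymp Nb/\mu\to\infty,\qquad
\frac{\ell}{Nb}\asymp(Nb\sqrt\mu)^{-2/3}\to0.
\]
So $V'(b+\ell u/N)/V'(b)\to1$ uniformly for bounded $u$, and (\ref{local})
holds with $W(u)=u$. Thus the rescaled points converge to the extended Airy
process. To obtain (\ref{airy}) we must show that no path escapes to the
right, and that the paths are tight.

Let $0\le\chi\le1$ be $0$ for $x\le a$ and $1$ for $x\ge a+\ell$, with
$|\chi''|\le C\ell^{-2}$. We multiply (\ref{diss}) for $\Phi=\Psi$ by
$\chi$ and sum over $x$. This gives
\[
\sum_x2\chi(x)\sinh(U(x))\rho(x)\le\sum_x(p*\chi-\chi)(x)e^{-U(x)}\rho(x)
\le C\ell^{-2}.
\]
In the last step we used (\ref{smooth}) for $|x-a|\le2\ell$, and the
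moments of $p$ for the other $x$, as in Section 4. To the right of $a$ the
potential $U$ is non-negative and increasing. Hence by (\ref{local}),
\[ \limsup\sum_{x>a+R\ell}\rho(x)\le C/R\qquad\text{for }R\ge1, \]
with $C$ independent of $R$. The Airy point process has infinitely many
points and a largest one. Together with the vague convergence, this proves
(\ref{airy}) in the sense of finite dimensional distributions.

For tightness, fix $i$ and let $\pi_i$ be the law of $x_i(0)$. If $x$ and
$y$ are the $i$th points of $X$ and $Y$, then
$S(X,Y)\le K(x,y)S(X\setminus\{x\},Y\setminus\{y\})$. From (\ref{chain})
and $\|S\|=1$ we get
\[
\mathbb P(x_i(0)=x,\ x_i(1)=y)\le Cp(x-y)\sqrt{\pi_i(x)\pi_i(y)}.
\]
Summing over $x$ with $y-x=k$ fixed, we find
$\mathbb P(x_i(1)-x_i(0)=k)\le Cp(k)$. So the increments have a bounded
fourth moment.

We now use the forward and backward martingale decomposition of Lyons and
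Zheng, in the discrete form of \cite{NPSS}. Let $\alpha(X)$ be the
conditional mean of $x_i(1)-x_i(0)$ given $X(0)=X$, and put
\[ \xi_j^\pm=x_i(j\pm1)-x_i(j)-\alpha(X(j)). \]
The $\xi_j^+$ are martingale differences. By reversibility the $\xi_j^-$
are martingale differences in reversed time. Since
\[ x_i(2t)-x_i(0)=\sum_{j=1,3,\dots,2t-1}(\xi_j^+-\xi_j^-), \]
Burkholder's inequality gives $\mathbb E|x_i(t)-x_i(0)|^4\le Ct^2$, first
for even $t$ and then for all $t$. By stationarity and Kolmogorov's
criterion, the rescaled paths in (\ref{airy}) are tight for locally uniform
convergence. This proves part (b), and with it Theorem \ref{theo2}.

\end{document}
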